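# ε-regularity for the Keller–Segel system in dimensions N ≥ 3: infinite-time blow-up and the size of the blow-up set

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We study
$$u_t=\Delta u-\operatorname{div}(u\nabla v),\qquad -\Delta v=u,\qquad u(0)=u_0\ge0\quad\text{in }\mathbb R^N,\ N\ge3,\tag{1.1}$$
where $\nabla v=\nabla G*u$ and $G$ is the Newtonian kernel. No symmetry is assumed.

We use the standard local theory (see [5, 9]). A bounded $u_0\not\equiv0$ that lies in some $L^p$, $p<N$, generates a maximal solution on $[0,T)$. It is smooth and positive for $t>0$. The functions $u$, $\nabla v$ and their derivatives are bounded on compact subintervals of $(0,T)$. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$.

### Previous results

*Global solutions.* For $N=2$, finite-mass solutions can blow up in infinite time [2]. For $N\ge10$, Senba [16] ($N\ge11$) and Colasuonno–Winkler [7] found radial solutions that blow up in infinite time. Naito–Senba [15] gave the sharp criterion for radial data below $2(N-2)|x|^{-2}$. These examples all have $|x|^{-2}$ tails. Small data decay [9]. To my knowledge it was not known, for any $N\ge3$, whether every global solution with compactly supported data is bounded.

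*Finite-time blow-up.* For $N=2$ the blow-up set is finite [17]. For $N\ge3$, lower bounds on the final profile are known for classes of radially decreasing solutions [1, 6, 18]. For $N=3$, blow-up along circles was constructed in [3, 14]. I know of no unconditional bound on the blow-up set for $N\ge3$.

*Steady states.* These solve $-\Delta v=e^v$. For this equation ε-regularity was proved by Da Lio [10] for $N=3$, and recently by Fu–Wang–Wang–Wu [13] for all $N$.

### New results

**Theorem 1.** *There are $\delta_N,C_N>0$ with the following property. Let $u_0=f+g$ be bounded and nonnegative, where $\|f\|_1\le M$ and, for some $\delta\le\delta_N$,*
$$|\{|g|>\lambda\}|\le(\delta/\lambda)^{N/2}\quad\text{for all }\lambda>0 .$$
*Put $t_0=C_NM^{2/(N-2)}$. Then either $T\le t_0$, or $T=\infty$ and*
$$\|u(t)\|_\infty\le C_N\big(\delta\,t^{-1}+M\,t^{-N/2}\big)\qquad(t>t_0).$$

So a solution of mass $M$ either blows up by time $C_NM^{2/(N-2)}$ or decays at the rate of the heat kernel. Infinite-time blow-up is impossible if $u_0\in L^{N/2}$, and it always requires
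$$\limsup_{|x|\to\infty}|x|^2u_0(x)\ge c_N>0 .$$
For $N\ge10$ the power $|x|^{-2}$ is optimal by [7, 15]. I do not determine the best $c_N$.

Let $\mathcal S$ be the set of points $x_0$ such that $u$ is unbounded in every neighbourhood of $(x_0,T)$.

**Theorem 2.** *Let $u_0\ge0$ be bounded, with mass $M$ and finite second moment, and let $T<\infty$. Then $\mathcal S$ is nonempty and compact, and $u(t)$ converges weakly to a measure $u_T$ as $t\to T$. Moreover:*

*(a) $\dim_{\mathcal H}\mathcal S\le N-2$.*

*(b) If $N=3$, then $\limsup_{r\to0}u_T(B_r(x_0))/r\ge c$ for every $x_0\in\mathcal S$, and $\mathcal H^1(\mathcal S)\le CM$. Here $c,C>0$ are absolute constants.*

*(c) If $x_0\in\mathcal S$, then near $x_0$ the measure $u_T$ has neither a density in $L^{N/2}$ nor a density that is $o(|x-x_0|^{-2})$. In particular, $\|u(t)\|_{L^{N/2}(B_r(x_0))}\to\infty$ as $t\to T$, for every $r>0$.*

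Part (b) matches the circles of [3, 14]. Parts (a) and (b) are analogues of the Caffarelli–Kohn–Nirenberg theorem [4], and (c) is an analogue of [11].

Both theorems rest on a local result. Put $J=\nabla u-u\nabla v$, so that $u_t=\operatorname{div}J$. For a time interval $I$, let $d_I(t)$ be the distance from $t$ to the endpoints of $I$. With $B=B_r(x)$, define
$$\mathcal A(x,r,I)=\sup_{t\in I}\int_B\Big(\frac u{r^{N-2}}+\frac{|\nabla v|}{r^{N-1}}\Big)+\frac1{r^N}\int_I\!\int_B|\nabla v|^2,$$
$$\mathcal D(x,r,I)=\frac1{r^N}\int_I d_I(t)\Big[\int_B\frac{|J|^2}u+\frac1{r^N}\Big(\int_B|\nabla v|^2\Big)^2\Big]dt .$$
We omit $x$ when $x=0$.

**Theorem 3.** *For every $k\ge1$ there are $\varepsilon_k,C_k>0$ with the following property. Let $(u,v)$, $u>0$, be a smooth solution of the two equations in (1.1) on $B_1\times I$, $I=[-1,0)$. If $\mathcal A(1,I)\le\varepsilon\le\varepsilon_k$ and $\mathcal D(1,I)\le\varepsilon^{-k}$, then $u\le C_k\varepsilon$ on $B_{1/4}\times[-\frac1{16},0)$.*

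**Method.** The key step is Proposition 9: the Dirichlet energy of $v$ is superlinearly small when $\mathcal A$ is small. Away from the endpoints of $I$, this follows from two fixed-time inequalities and a local free energy inequality. Near the endpoints we use a bounded two-point functional, in the spirit of interaction Morawetz estimates [8]. The stress tensor and its radial identity are classical and are also the starting point of [13]. Proposition 5 is a quantitative counterpart, with $J\neq0$, of the harmonic approximation in [13]. The idea of getting a priori bounds from the absence of blow-up, used in Lemma 7, is familiar from [12].

## 2. Preliminaries

The equations and the quantities $\mathcal A,\mathcal D$ are invariant under $(u,v)\mapsto(r^2u,v)(rx,r^2t)$. Both quantities increase with $I$. Statements for compact $I$ extend to half-open $I$ by exhaustion. For solutions of (1.1), Fubini's theorem gives
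$$\int_{B_r(x)}\Big(\frac u{r^{N-2}}+\frac{|\nabla v|}{r^{N-1}}\Big)\le Cr\int_{\mathbb R^N}\frac{u(y)\,dy}{(r+|y-x|)^{N-1}} .\tag{2.1}$$

Adding dummy variables preserves the two equations and increases $\mathcal A,\mathcal D$ by at most a constant factor. **We therefore carry out all local arguments in $\mathbb R^n$, $n=\max\{N,5\}$**, with $G,\mathcal A,\mathcal D$ defined in dimension $n$.

We have $J=\operatorname{div}\mathsf T$, where $\mathsf T=(u-\frac12|\nabla v|^2)\mathrm{Id}+\nabla v\otimes\nabla v$. Hence, for $\varphi\in C_c^2$,
$$\int u_t\varphi=\int u\Delta\varphi+\int q[\varphi](\nabla v),\qquad q[\varphi](\xi):=D^2\varphi(\xi,\xi)-\tfrac12\Delta\varphi\,|\xi|^2 .\tag{2.2}$$

Writing $z=y-x$, define
$$(m,\sigma,p,j)(x,r)=\frac{r^{2-n}}{|S^{n-1}|}\int_{B_r(x)}\Big(u,\ |\nabla v|^2,\ \frac{r^2-|z|^2}2u,\ z\cdot J\Big)dy,$$
$$V_r(x)=\int_0^rm(x,s)\frac{ds}s,\qquad \Phi_r(x)=\int_r^1p(x,s)\frac{ds}s,\qquad V=V_1,\qquad\Phi=\Phi_0 .$$
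Then
$$V_r(x)=\int_{B_r(x)}(G(z)-G(r))\,u,\qquad \Phi(x)\ge c\int_{B_{1/4}(x)}|z|^{4-n}u,\qquad p\le \tfrac12r^2m,$$
and
$$m(x,s)\ge2^{2-n}m(x,r)\qquad(r\le s\le2r).\tag{2.3}$$

Integrating $z\cdot\operatorname{div}\mathsf T$ over $B_r(x)$ gives
$$j=r\partial_r\big(m-\tfrac\sigma2\big)-2m+\overline{(r\partial_rv)^2},$$
where the bar is the mean over $\partial B_r(x)$. Since $\overline{r\partial_rv}=-m$ and $u_t=\operatorname{div}J$,
$$r\partial_r\big(\tfrac\sigma2-m\big)\ge m^2-2m-j,\qquad \partial_tp=j .\tag{2.4}$$

## 3. Estimates at a fixed time

In this section $u>0$ and $v$ are smooth on $\overline{B_{10}}$, and $-\Delta v=u$. Put
$$\mu=\int_{B_{10}}u,\quad E=\int_{B_{10}}|\nabla v|^2,\quad D=\int_{B_{10}}\frac{|J|^2}u,\quad Q=\mu+E+D,\quad\ell=\mu^{1/n}.$$
We assume that $\mu$ is smaller than a dimensional constant. For $x\in B_5$ let
$$\mathcal M(x)=\sup_{r\le1}\frac1{|B_r|}\int_{B_r(x)}(u+|\nabla v|^2),\qquad w(x)=\sup_{r\le1}\frac{\int_{B_r(x)}|J|}{\int_{B_r(x)}u},$$
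$$\Lambda=\tfrac12\log(e^2+\mathcal M),\qquad r_0=e^{-\Lambda},\qquad\Gamma=(2\Lambda-V)_+ .$$
For $r\le1$ we have $m+\sigma\le(r/r_0)^2$ and $|j|\le rwm$. Besicovitch's maximal theorem for the measure $u\,dx$ gives $\int_{B_5}uw^2\le CD$.

**Lemma 4.**

*(a) $\int_{B_r(x)}uV_r\le C\int_{B_{3r}(x)}|\nabla v|^2$ whenever $B_{3r}(x)\subset B_{10}$. In particular, $\int_{B_5}uV\le CE$.*

*(b) $\int_{B_1}|\nabla v|^2\le C\int_{B_2}uV+C\big(\int_{B_2}(u+|\nabla v|)\big)^2$.*

*(c) $\int_{B_5}u^2e^{-V}\le CQ$.*

*(d) $\int_{B_5}ue^{\Gamma/8}\le CQ|\log\mu|$.*

*Proof.* (a) Let $W=G*(u1_{B_{2r}(x)})$, and let $\zeta$ be a cutoff between $B_{2r}(x)$ and $B_{3r}(x)$. By Sobolev's inequality,
$$\|\nabla W\|_2^2=\int_{B_{2r}(x)}uW\le\int\nabla v\cdot\nabla(\zeta W)\le C\|\nabla v\|_{L^2(B_{3r}(x))}\|\nabla W\|_2 .$$
Since $V_r\le W$ on $B_r(x)$, the claim follows.

(b) Let $W=G*(u1_{B_2})$. Then $\|\nabla W\|_2^2\le\int_{B_2}uV+C(\int_{B_2}u)^2$. The function $v-W$ is harmonic in $B_2$, so its gradient on $B_1$ is at most $C\int_{B_2}(u+|\nabla v|)$.

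(c) Let $W=G*(u1_{B_7})$. On $B_6$ we have $W\le V+C$ and $|\nabla(v-W)|^2\le C(E+\mu^2)$. Let $\zeta$ be a cutoff between $B_5$ and $B_6$, and let $f=\zeta\sqrt u\,e^{-W/2}$. Then $\int e^W|\nabla f|^2\le CQ$. Testing $-\Delta W=u$ with $f^2(1+e^{-W})$ gives
$$\int uf^2\le\int\big(4f|\nabla f||\nabla W|-f^2e^{-W}|\nabla W|^2\big)\le4\int e^W|\nabla f|^2 .$$

(d) The weak maximal inequality gives
$$\int_{B_5}\frac{\mathcal M}{\Lambda^2}\le C\int_0^\infty\frac{\min\{1,Q/s\}}{\log^2(e^2+s)}ds\le CQ|\log\mu| .$$
Let $\Xi=1+V+ue^{-V}+\mathcal M/(u\Lambda^2)$. Since $\Lambda\le V+\Gamma$,
$$e^\Gamma\le e^2+\frac{\mathcal M}{u\Lambda^2}\cdot ue^{-V}\cdot\Lambda^2\le e^2+\Xi^4(1+\Gamma)^2 .$$
So $e^{\Gamma/8}\le C\Xi$. Now use (a) and (c). ∎

Fix $x\in B_5$ and $r\le\frac12$, and put
$$L(r)=\int_r^1(2-m)\frac{ds}s,\qquad Z(r)=\int_r^1(2-m)^2\frac{ds}s,\qquad\mathcal J(r)=\int_r^1|j|\frac{ds}s,\qquad Z_0=Z(r_0).$$
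Note that $L(r)\le\sqrt{Z(r)|\log r|}$ and $L(r_0)=2\Lambda-V+V_{r_0}\le\Gamma+1$.

By (2.3), $m(r)\le CV$ and $m(r)\le C+C\sqrt{Z(r)}$. Integrate (2.4) over $[r,1]$. Using $m^2-2m\ge-2m$, respectively $m^2-2m=(2-m)^2-2(2-m)$, we get
$$\sigma(r)\le C(E+V+\mathcal J(r)),\tag{3.1}$$
$$\sigma(r)+Z(r)\le C(1+E)+4L(r)+2\mathcal J(r).\tag{3.2}$$
For $r\le r'\le1$,
$$\mathcal J(r)-\mathcal J(r')\le w\int_r^{r'}m\,ds\le wr'\big(2+\sqrt{Z(r)}\big).\tag{3.3}$$
On $[\ell,1]$ we have $m\le C\ell^2$, so $\mathcal J(\ell)\le Cw\ell$. Thus $2\mathcal J(r)\le\frac12Z(r)+C(1+\ell^2w^2)$, and (3.2) gives
$$\sigma(r)\le C(1+E+\ell^2w^2+|\log r|),\qquad Z_0\le C_0(1+E+\ell^2w^2+\Gamma).\tag{3.4}$$

**Proposition 5.** *There is $\gamma=\gamma(n)\in(0,\frac1{20n})$ such that*
$$\int_{B_1}|\nabla v|^2\le C\mu^\gamma Q+C\Big(\int_{B_2}|\nabla v|\Big)^2 .$$

*Proof.* By Lemma 4(b) it suffices to show $\int_{B_2}uV\le C\mu^\gamma Q$. Call $x\in B_3$ *active* if $r_0(x)\le\sqrt\ell$. At other points $V\le V_\ell+C\ell^2\le C\ell$, so they contribute at most $C\mu\ell$.

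At an active point $Z_0\ge\frac12|\log\ell|$, because $m\le1$ on $[\ell,1]$. We also have
$$\Gamma\le16\gamma|\log\mu|+8\mu^{2\gamma}e^{\Gamma/8}.$$
For small $\gamma$, the term $C_0(1+16\gamma|\log\mu|)$ in (3.4) is therefore at most $Z_0/2$. So at active points
$$1\le Z_0\le C\mathcal R,\qquad\mathcal R:=E+\ell^2w^2+\mu^{2\gamma}e^{\Gamma/8}.$$
By Lemma 4(d), $\int_{B_3}u\mathcal R\le C\mu^\gamma Q$.

For $x\in B_2$ let $r(x)$ be the largest $r\le1$ with $m(x,r)\ge2^{2-n}$, or $0$ if there is none. Then $r(x)\le\ell$. On $[r(x),1]$ we have $m\le1\le(2-m)^2$. Hence $V-V_{r(x)}\le1+Z_0\le C\mathcal R$ at active points.

It remains to bound $\int_{B_2}uV_{r(x)}$. Vitali's lemma gives disjoint balls $B^i=B_{r_i}(x_i)$, $r_i=r(x_i)$, $i\ge1$, such that each $x$ with $r(x)>0$ satisfies $x\in B_{3r_i}(x_i)$ and $r(x)\le3r_i$ for some $i$. Since $\int_{B^i}u\ge cr_i^{n-2}$, Lemma 4(a) gives
$$\int_{B_2}uV_{r(x)}\le C\sum_i\int_{B_{9r_i}(x_i)}|\nabla v|^2\le C\sum_i\int_{B^i}u(y)\,\sigma(y,10r_i)\,dy .$$

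Let $y\in B^i$. Then $m(y,2r_i)\ge c$, so $r_0(y)\le Cr_i$ and $y$ is active. For $r_i\le s\le\frac12$ we have $m(y,s)\le2^{n-2}m(x_i,2s)\le1$. Hence $|\log r_i|\le Z_0(y)+C$. By (3.4), $\sigma(y,10r_i)\le C\mathcal R(y)$, which completes the proof. ∎

Localising the free energy will require a second-moment bound.

**Proposition 6.** *Suppose $\mu^\gamma\le\theta\le1$ and $\Phi\le\theta$ on $B_6$. Then*
$$\int_{B_3}u\,(1+V^2+\log^2u)\le C\mathcal O,\qquad\mathcal O:=\mu\log^2\mu+E+\sqrt\theta\,(D+E^2).$$

*Proof.* We have $\Gamma^2\le\log^2\mu+C\mu^{1/16}e^{\Gamma/8}$ and $\log(2+w)\le\log(2/\mu)+\mu w$. So the function $H=1+E+\Gamma+\log(2+w)$ satisfies $\int_{B_5}uH^2\le C\mathcal O$.

Also $\log u\le2\Lambda\le V+\Gamma$, and the set $\{u\le1\}$ contributes at most $C\mu\log^2\mu$ to $\int_{B_3} u\log^2u$. It therefore suffices to bound $\int\chi uV^2$, where $\chi$ is a smooth cutoff between $B_3$ and $B_4$. Put
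$$X=\int\chi(x)u(x)\int_0^{1/4}\sigma(x,r)\frac{dr}r\,dx .$$

*Step 1: reduction to $X$.* If $|x-y|<r$, then $|\chi(x)-\chi(y)|\le Cr$. By (3.4), the error made in exchanging $\chi(x)$ and $\chi(y)$ in the integrals below is at most
$$C\int_{B_5}u\int_0^{1/4}\sigma\,dr\le C\mathcal O .$$
Use $V\le V_{1/12}+C\mu$, the identity $V_{1/12}^2=2\int_0^{1/12}mV_r\frac{dr}r$, Fubini's theorem and Lemma 4(a). They give
$$\int\chi uV^2+\int\chi V|\nabla v|^2\le C(X+\mathcal O).\tag{3.5}$$

*Step 2: a pointwise bound.* For $\delta\in(0,1)$ and $r_0\le r\le\frac14$, we claim
$$\sigma(x,r)\le\delta\Lambda+C_\delta\big(H+\mathcal J(r)\big).\tag{3.6}$$
If $r\ge1/(2+w)$, this follows from (3.2) and $4L\le Z+4|\log r|$.

Otherwise (3.3) gives $\mathcal J(r_0)\le\mathcal J(r)+2+\sqrt{Z_0}$. Then (3.2) at $r_0$ gives $Z_0\le C(H+\mathcal J(r))$. Now use (3.2) at $r$, with $L(r)\le\sqrt{\Lambda Z_0}$.

*Step 3: splitting $X$.* The radii $r\le r_0(x)$ contribute at most $\mu$ to $X$. The other radii have $dr/r$-measure at most $\Lambda\le V+\Gamma$.

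By (3.6), the pairs $(x,r)$ among these with $C_\delta\mathcal J(x,r)\le\delta V(x)$ contribute at most $C\delta\int\chi uV^2+C'_\delta\mathcal O$. Using (3.5), fix $\delta$ so that this is at most $X/2+C\mathcal O$.

For the remaining pairs, let
$$\mathcal E(y)=\int_{B_6}|J(z)|\,|y-z|^{3-n}dz .$$
If $|y-x|\le r$, then $\mathcal J(x,r)\le C\mathcal E(y)$, and so $V(x)\le C\mathcal E(y)$.

For any $\tau>0$, let $K$ be the set of $x\in\overline{B_{1/4}(y)}$ with $V(x)\le\tau$. If $x'\in K$ is nearest to $y$, then $|x-x'|\le2|x-y|$ on $K$. Hence
$$\int_Ku(x)|x-y|^{2-n}dx\le CV(x')\le C\tau .\tag{3.7}$$
Apply this with $\tau=C\mathcal E(y)$, after Fubini's theorem and an exchange of $\chi(x)$ with $\chi(y)$. We obtain
$$X\le C(\mathcal O+Y),\qquad Y:=\int\chi\,\mathcal E\,|\nabla v|^2 .\tag{3.8}$$

*Step 4: a trace inequality.* Let $d\nu=1_{B_4}|\nabla v|^2(E+V+\mathcal E)^{-1}dy$. Its total mass is at most $1$. By (3.1), every ball of radius $r$ has $\nu$-measure at most $Cr^{n-2}$. Since $n\ge5$, a dyadic decomposition gives
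$$\int|y-z|^{3-n}|y-z'|^{3-n}d\nu(y)\le C|z-z'|^{4-n}.$$
By symmetry, Cauchy–Schwarz and the hypothesis on $\Phi$,
$$\int\mathcal E^2d\nu\le C\int_{B_6}\frac{|J(z)|^2}{u(z)}\int_{B_6}\frac{u(z')}{|z-z'|^{n-4}}dz'dz\le C\theta D .$$
Cauchy–Schwarz, (3.5) and (3.8) now give
$$Y^2\le C\theta D\int\chi(E+V+\mathcal E)|\nabla v|^2\le C\theta D\,(E^2+\mathcal O+Y).$$
So $Y\le C\mathcal O$. Then (3.8) and (3.5) finish the proof. ∎

## 4. Estimates in time

**Lemma 7.** *Let $0<a\le\theta$, with $\theta$ smaller than a dimensional constant. Fix $x$. Suppose $\Phi_a(x,t)\le\theta$ on $[t_1,t_2]$ and $\int_{t_1}^{t_2}\sigma(x,1,t)\,dt\le\theta$. Then*

*(i) $\Phi(x,t)\le4\theta$ for $t_1\le t\le t_2-a^3$;*

*(ii) $\Phi(x,t)\le\Phi(x,t_2)+3\theta$ for $t_1\le t\le t_2$.*

*Proof.* Let $0<\rho\le\frac12$ and $S=\int_\rho^1m^2\frac{dr}r$. By (2.3), $S\ge c\,m(\rho)^2$. So (2.4) gives
$$\partial_t\Phi_\rho\ge\int_\rho^1(m^2-2m)\frac{dr}r-m(\rho)-\sigma(1)\ge\frac S4-C|\log\rho|-\sigma(1).\tag{4.1}$$
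The function $Y(t)=\max_{0\le\rho\le a}(\Phi_\rho+\rho)$ is Lipschitz, and $\Phi\le Y\le\Phi+\theta$. For almost every $t$, $Y'=\partial_t\Phi_\rho$ at a maximiser $\rho$.

Suppose $Y>2\theta$. Then $\rho<a$. Also $\rho>0$, since $p(r)=O(r^4)$. Hence $p(\rho)=\rho$, so $m(\rho)\ge2/\rho$ and $S\ge c\rho^{-2}$. This absorbs the logarithm in (4.1). Moreover $Y-2\theta\le\Phi_\rho-\Phi_a\le a^2\sqrt S/4$. Therefore
$$Y'\ge a^{-4}(Y-2\theta)^2-\sigma(1)\quad\text{a.e. on }\{Y>2\theta\}.$$
This proves (ii).

If $Y(t')>4\theta$, put $\tilde Y=Y-3\theta+\int_{t'}^t\sigma(1)$. Then $\tilde Y\le Y-2\theta$, $\tilde Y(t')>\theta$ and $\tilde Y'\ge a^{-4}\tilde Y^2$. So $\tilde Y$ becomes infinite before time $t'+a^4/\theta\le t'+a^3$. This proves (i). ∎

From now on we write
$$\theta=\varepsilon^{\gamma/5}.$$

**Lemma 8.** *Let $|I|\le1$, $\mathcal A(10,I)\le K\varepsilon$, and $\Phi\le K\theta$ on $B_6\times I$. If $\varepsilon$ is small in terms of $K$, then*
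$$\mathcal D(1,I)\le C_K\big(\theta^{1/4}\mathcal D(10,I)+\varepsilon/\theta\big).$$

*Proof.* We use the notation of Section 3 at each time. Let $\chi$ be a cutoff between $B_1$ and $B_{3/2}$, and $\zeta$ a cutoff between $B_2$ and $B_3$. Put
$$W=G*(\zeta u),\qquad\mathcal F=\int\chi\big(u\log u-u-\tfrac12uW\big).$$
Then $\mathcal F'=-\int J\cdot\nabla\big[\chi(\log u-W)-\frac12\mathcal C\big]$, where
$$\mathcal C(x)=\zeta(x)\int G(x-y)\big(\chi(y)-\chi(x)\big)\zeta(y)u(y)\,dy .$$
We have $|\nabla\mathcal C|\le CW\le C(V+\mu)$ on $B_3$, and $|\nabla(v-W)|\le C\varepsilon$ on $B_{3/2}$. Proposition 6 gives
$$\mathcal F'+\int\chi\frac{|J|^2}u\le C\sqrt{D\,\mathcal O}\le C\theta^{1/4}(D+E^2)+C\theta^{-1/4}(\varepsilon\log^2\varepsilon+E).\tag{4.2}$$

Next use $\log_+u\le V+|\log s|+sue^{-V}$ with $s=\theta d_I(t)$. Lemma 4(a) and (c) give
$$|\mathcal F|\le C\big(E+\varepsilon|\log\varepsilon|+\varepsilon|\log d_I|+\theta d_ID\big).$$
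Multiply (4.2) by $d_I$ and integrate by parts in time, using $|d_I'|\le1$. This bounds the first term of $\mathcal D(1,I)$.

For the second term, Lemma 4(b) and Cauchy–Schwarz give $(\int_{B_1}|\nabla v|^2)^2\le C\varepsilon\mathcal O+C\varepsilon^4$. ∎

**Proposition 9.** *Let $\alpha=\gamma^2/5$. For each $k\ge1$ there is $R=R(k)\ge30$ with the following property. If $|I|\le1$, $\mathcal A(R,I)\le\varepsilon$ and $\mathcal D(R,I)\le\varepsilon^{-k}$, then*
$$\int_I\!\int_{B_1}|\nabla v|^2\le C_k\,\varepsilon^{1+\alpha}.$$

*Proof.* Constants may depend on $k$, and we may assume that $\varepsilon$ is small. Let
$$i_0=\lceil20(k+1)/\gamma\rceil,\qquad R=10i_0+30,\qquad I_0=\{t\in I:d_I(t)\le2\theta^3\}.$$

*Step 1: times outside $I_0$.* Let $I'$ be $I$ with its final segment of length $\theta^3$ removed. For $x\in B_{R-1}$ and $\theta\le r\le1$ we have $m\le C\varepsilon\theta^{2-n}\le\theta$. Lemma 7 with $a=\theta$ gives $\Phi\le4\theta$ on $B_{R-1}\times I'$.

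Put $\mathcal D_i=\sup_{|x|\le10i}\mathcal D(x,1,I')$. Lemma 8 and a covering give
$$\mathcal D_i\le C\theta^{1/4}\mathcal D_{i+1}+C\varepsilon/\theta\qquad(1\le i\le i_0).$$
Since $\mathcal D_{i_0+1}\le C\varepsilon^{-k}$, we get $\mathcal D_1\le C\varepsilon/\theta$. On $I\setminus I_0$ we have $d_{I'}\ge\theta^3$. So Proposition 5 gives
$$\int_{I\setminus I_0}\int_{B_1}|\nabla v|^2\le C\varepsilon^\gamma\cdot\varepsilon\theta^{-4}+C\varepsilon^2\le C\varepsilon\theta .$$

*Step 2: a two-point functional.* Put
$$\eta=\frac\gamma{20k},\qquad\lambda=\varepsilon^{1/(n+1)},\qquad\rho(t)=\varepsilon^kd_I(t).$$
These choices give
$$\lambda\le\theta^2,\qquad\int_{I_0}\rho^{-\eta}dt\le C\theta^2,\qquad\int_I\rho^2\int_{B_3}\frac{|J|^2}u\,dt\le C\varepsilon .\tag{4.3}$$
Define the kernels
$$s=(\rho^2+|z|^2)^{1/2},\qquad\psi=s^{4-n}+s^{4-n+\eta},\qquad\kappa=s^{2-n+\eta}+\rho^2s^{-n}.$$
We only use them for $|z|\le6$. For $0<a\le n-4$, direct computation gives
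$$q[s^{-a}](\xi)=\frac a2s^{-a-2}\Big(n-4-a+(a+2)\frac{\rho^2}{s^2}\Big)|\xi|^2+a(a+2)s^{-a-4}(z\cdot\xi)^2 .$$
Hence
$$q[\psi](\xi)\ge c\kappa|\xi|^2,\qquad(\nabla\psi\cdot\xi)^2\le\psi\,q[\psi](\xi).\tag{4.4}$$
By Cauchy–Schwarz, the second inequality is preserved by sums and by convolution with nonnegative functions.

Let $\chi$ be the fourth power of a cutoff between $B_2$ and $B_3$. Define $\phi$ by $\phi(0)=0$ and $\phi'(\tau)=(1+\tau/\lambda)^{-1-1/n}$. Put
$$f=\chi u,\quad F=\psi*f,\quad\tilde f=\phi'(F)f,\quad\Psi=\phi(F)+\psi*\tilde f,\quad\mathcal I=\int f\phi(F).$$
Then $0\le\mathcal I\le C\lambda\varepsilon$ and
$$\mathcal I'=\int u_t\,\chi\Psi+\int\tilde f\,(\partial_t\psi*f).$$

For a kernel $b$ write $\langle b\rangle=\phi'(F)\,(b*f)+b*\tilde f$. The nearest-point argument of (3.7) gives $\psi*(f1_{\{F\le\tau\}})\le C\tau$. Summing over the levels $\tau=2^i\lambda$ gives
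$$\Psi+\langle\psi\rangle\le C\lambda .$$

Since $\phi''<0$ and $\tau|\phi''(\tau)|\le(1+\frac1n)\phi'(\tau)$, (4.4) implies
$$q[\phi(F)](\xi)\ge\phi'q[F](\xi)-\tfrac12|\phi''|(\nabla F\cdot\xi)^2\ge\tfrac14\phi'q[F](\xi).$$
We also have $|\nabla F|^2\le CF\,(s^{2-n}*f)$. So on $B_3$,
$$q[\Psi](\xi)\ge c\langle\kappa\rangle|\xi|^2,\qquad|\nabla\Psi|\le C\langle s^{3-n}\rangle,\qquad\Delta\Psi\ge-C\langle s^{2-n}\rangle .$$
Young's inequality gives $|\nabla\chi|s^{3-n}\le\delta\chi\kappa+C_\delta\psi$ for every $\delta>0$. Also $\kappa+|\partial_t\psi|\le Cs^{2-n}$. Therefore (2.2) gives
$$\mathcal I'\ge c\int\chi\langle\kappa\rangle|\nabla v|^2-C\int\tilde f\,(s^{2-n}*f)-C\lambda\int_{B_3}(u+|\nabla v|^2).$$

To absorb the middle term, write $f=-\chi\Delta v$ and integrate by parts:
$$s^{2-n}*f\le C\,s^{1-n}*(\sqrt\chi\,|\nabla v|)\le\delta\,\kappa*(\chi|\nabla v|^2)+C_\delta\rho^{-\eta}.$$
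Here we used $\int s^{-n-\eta}dz\le C\rho^{-\eta}$. Integrating over $I_0$ and using (4.3), we get
$$\int_{I_0}\int\chi\,\phi'(F)\,(\kappa*f)\,|\nabla v|^2\le C\varepsilon\theta^2 .\tag{4.5}$$

*Step 3: the set where $\kappa*f\ge\theta$.* We claim that $\phi'(F)(\kappa*f)\ge c\theta$ on this set. This is clear if $F\le\lambda$. If $F>\lambda$, then Hölder's inequality and $\int f\le C\varepsilon$ give
$$\kappa*f\ge c\,\varepsilon(F/\varepsilon)^{\frac{n-2-\eta}{n-4}}\ge c\,\varepsilon(F/\varepsilon)^{1+\frac1n}=c\,(F/\lambda)^{1+\frac1n},$$
which proves the claim. By (4.5), this set contributes at most $C\varepsilon\theta$ to $\int_{I_0}\int_{B_1}|\nabla v|^2$.

*Step 4: the set $\Omega_t=B_1\cap\{\kappa*f<\theta\}$.* Take a maximal $\rho$-separated set $\{y_i\}\subset\Omega_t$. The term $\rho^2s^{-n}$ of $\kappa$ gives $m(y_i,10\rho)\le C\theta$. Also $|\nabla(v-G*f)|\le C\varepsilon$ on $B_{3/2}$. So the mean of $|\nabla v|$ over $B_{2\rho}(y_i)$ is at most
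$$C\varepsilon+C(s^{1-n}*f)(y_i)\le C\varepsilon+C\big(\theta\,(s^{-n-\eta}*f)(y_i)\big)^{1/2}.$$
Apply Proposition 5 at scale $\rho$ around each $y_i$. Sum over $i$, using bounded overlap and $\rho^n\sum_is(y_i-y)^{-n-\eta}\le C\rho^{-\eta}$. This gives
$$\int_{\Omega_t}|\nabla v|^2\le C\theta^\gamma\int_{B_2}\Big(u+|\nabla v|^2+\rho^2\frac{|J|^2}u\Big)+C\varepsilon\rho^{-\eta}.$$
By (4.3), the integral of this over $I_0$ is at most $C\varepsilon\theta^\gamma=C\varepsilon^{1+\alpha}$. ∎

## 5. Proof of Theorem 3

Assume first the hypotheses of Proposition 9. Let $h\in(0,\frac18)$, let $\chi$ be a cutoff between $B_{1/4}$ and $B_{1/2}$, and put
$$\varphi_h(y)=\chi(y)\,h\,(h^2+|y|^2)^{(1-n)/2}.$$
The function $v-G*(\chi u)$ is harmonic in $B_{1/4}$, with gradient at most $C\varepsilon$ on $B_{1/8}$. Together with Proposition 9 this gives, for $I'\subset I$,
$$\mathcal A(h,I')\le Ch\varepsilon+C_h\varepsilon^{1+\alpha}+C\sup_{t\in I'}\int u\varphi_h .\tag{5.1}$$
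Here $C$ depends on $k$ but not on $h$.

Suppose $I=[-1,0]$ and $t\ge-\frac14$. Let $\zeta$ be a cutoff equal to $1$ on $B_{3/4}\times[-\frac12,0]$ and vanishing near the parabolic boundary of $B_1\times I$. At times $t'<t$ use the test function $\zeta\,e^{(t-t')\Delta}\varphi_h$ in (2.2). Where $\zeta$ is not locally constant, $e^{(t-t')\Delta}\varphi_h$ and its gradient are at most $C\|\varphi_h\|_1\le Ch$. The quadratic term is controlled by Proposition 9. So $\int u(t)\varphi_h\le Ch\varepsilon+C_h\varepsilon^{1+\alpha}$.

Choosing first $h$ and then $\varepsilon$ small, we obtain
$$\mathcal A(h,[-h^2,0])\le(h/R)^{1/2}\varepsilon .\tag{5.2}$$

Now assume the hypotheses of Theorem 3. Fix $(y,t)\in B_{1/2}\times[-\frac14,0)$, and write $\mathcal A_r,\mathcal D_r$ for the two quantities on $B_r(y)\times[t-r^2,t]$. We have $\mathcal A_{1/2}\le C\varepsilon$. For small $\varepsilon$ and all $r\le\frac12$,
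$$\mathcal D_r\le r^{-2n}\varepsilon^{-k}\le(2C\varepsilon\sqrt r)^{-(k+4n)}.$$
So (5.2), with $k+4n$ in place of $k$, can be iterated along $r=\frac12(h/R)^i$. It follows that
$$\mathcal A_r\le C_k\varepsilon\sqrt r\qquad(0<r\le\tfrac12).$$

Suppose that $u\le Kr^{-2}$ on such a cylinder. Elliptic estimates give $|\nabla v|\le C_K/r$ on the cylinder of half the radius. The local maximum principle for $u_t-\Delta u+\nabla v\cdot\nabla u=u^2$ then gives
$$r^2u(y,t)\le C_K\mathcal A_r\le C_{K,k}\,\varepsilon .\tag{5.3}$$

Let $d(y,t)=\min\{\frac12-|y|,(t+\frac14)^{1/2}\}$. For $t_*<0$, let $(y,t)$ maximise $d^2u$ on $\overline{B_{1/2}}\times[-\frac14,t_*]$. If the maximum exceeds $4$, then $r=u(y,t)^{-1/2}<d/2$, and $u\le4r^{-2}$ on the corresponding cylinder. This contradicts (5.3). So $u\le4/d^2$, and (5.3) with $r=\frac18$ proves the theorem. ∎

## 6. Proof of Theorem 1

Suppose $0<t<T$, and suppose $\varepsilon:=\delta+Mt^{1-N/2}$ is smaller than a dimensional constant. We show that $T>2t$ and $\|u(t)\|_\infty\le C\varepsilon/t$. This implies the theorem. By scaling we may take $t=1$.

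*Mass bounds.* Let $r\ge1$, $\lambda_0=\varepsilon r^{-2}$ and $\lambda(t)=\lambda_0/(1-\lambda_0t)$. The function $z=u-\lambda$ solves
$$z_t=\Delta z-\operatorname{div}(z\nabla v)+\lambda z .$$
Compare $z$ with the solution of this linear equation that has data $z(0)_+$. For $t\le1$ we get
$$\int_{\mathbb R^N}(u(t)-2\lambda_0)_+\le2\int_{\mathbb R^N}(u_0-\lambda_0)_+\le C\varepsilon r^{N-2}.$$
So every ball of radius $r\ge1$ has mass at most $C\varepsilon r^{N-2}$. By (2.1), the first term of $\mathcal A(x,r,[0,1])$ is at most $C\varepsilon$ for all $x$ and all $r\ge1$.

*Descent from large scales.* Let $I_i=[\frac14,1-2^{-i-2}]$. We claim that for all $i\ge-1$,
$$\sup_x\,2^{-in}\int_{I_i}\int_{B_{2^i}(x)}|\nabla v|^2\le\varepsilon .\tag{6.1}$$
This holds for large $i$, because $\nabla v$ is bounded and the mean of $|\nabla v|$ over $B_{2^i}(x)$ is at most $C\varepsilon2^{-i}$.

Assume (6.1) for some $i\ge0$. Rescale the length $2^i$ to $1$, keeping the names of the intervals. By covering, $\mathcal A(x,R(1),I_i)\le C\varepsilon$ for all $x$.

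Let $a=\theta2^{-i}$. The mass bounds give $m(x,r)\le C\varepsilon\theta^{2-n}\le\theta$ for $r\ge a$. In the original units, a time span $a^3$ has length $\theta^32^{-i}\le2^{-i-2}$. So Lemma 7(i) gives $\Phi\le4\theta$ on $\mathbb R^n\times I_{i-1}$.

The number $\mathcal D_*=\sup_x\mathcal D(x,1,I_{i-1})$ is finite, because $|\nabla u|^2\le2u\|D^2u\|_\infty$. Lemma 8 and a covering give
$$\mathcal D_*\le C\theta^{1/4}\mathcal D_*+C\varepsilon/\theta .$$
Hence $\mathcal D_*\le C\varepsilon/\theta$. Proposition 9 with $k=1$ now bounds the left side of (6.1), at level $i-1$, by $C\varepsilon^{1+\alpha}\le\varepsilon$. The constants do not depend on $i$, so the claim follows.

*Conclusion.* The step $i=0$ gives, for all $x$,
$$\mathcal A(x,\tfrac12,[\tfrac14,\tfrac12])\le C\varepsilon,\qquad\mathcal D(x,\tfrac12,[\tfrac14,\tfrac12])\le1 .$$
By Theorem 3, $\|u(\frac12)\|_\infty\le C\varepsilon$. Comparison with $\lambda'=\lambda^2$ shows that the solution exists beyond time $2$, with $u\le2C\varepsilon$ on $[\frac12,2]$. ∎

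## 7. Proof of Theorem 2

*Global bounds.* Let $E$ and $D$ now denote the integrals of $|\nabla v|^2$ and $|J|^2/u$ over $\mathbb R^N$, and let $\mathcal F=\int u\log u-E/2$. We use the classical virial identity and free energy inequality (see [5]):
$$\frac d{dt}\int|x|^2u=2NM-(N-2)E=-2\int x\cdot J,\qquad\mathcal F(t)+\int_0^tD\le\mathcal F(0).$$
The first shows that the second moment is bounded, that $\int_0^TE<\infty$, and that $E^2\le C(1+D)$. The moment bound gives $\mathcal F\ge-C-E/2$. Integrating the free energy inequality in time, we get
$$\int_0^T\big[E+(T-t)(D+E^2)\big]dt<\infty .\tag{7.1}$$
By (2.2) and the moment bound, $u(t)$ converges weakly to a measure $u_T$ of mass $M$.

Take $r^2=T/2$ and $I=[T/2,T)$. By (2.1), (7.1) and the moment bound, $\mathcal A(x,r,I)$ and $\mathcal D(x,r,I)$ tend to $0$ as $|x|\to\infty$ in $\mathbb R^N$. By Theorem 3, $u$ is bounded outside a compact set. So $\mathcal S$ is compact and nonempty.

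*Three regularity criteria.* We show that $0\notin\mathcal S$ in each of the following cases.

- **(A)** $u_T(B_r)=O(r^{N-2+2\delta})$ as $r\to0$, for some $\delta\in(0,\frac12)$.
- **(B)** $N=3$ and $\limsup_{r\to0}u_T(B_r)/r<\varepsilon^2$, where $\varepsilon$ is a small absolute constant.
- **(C)** $u_T(B_r)=o(r^{N-2})$, and $u_T(B_r(x))\le Kr^{N-2}$ for some $K$ and all balls in a neighbourhood of $0$.

These criteria imply the theorem. Parts (a) and (b) follow from (A), (B) and the upper density theorem for Hausdorff measures. Both kinds of density in (c) satisfy (C). The last assertion of (c) follows by weak compactness in $L^{N/2}$.

Put
$$\Theta(r)=r\int_{\mathbb R^N}(r+|y|)^{1-N}du_T(y).$$
For small $r$ we have $\Theta(r)=O(r^{2\delta})$ in case (A), $\Theta(r)\le C\varepsilon^2$ in case (B), and $\Theta(r)=o(1)$ in case (C).

*Iteration on a fixed time interval.* Let $I=[T-\tau,T)$. Suppose
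$$\mathcal A(r,I)\le\varepsilon',\qquad\mathcal D(r,I)\le(\varepsilon')^{-k},\qquad\tau\le(r/R)^2 .$$
Rescale $r$ to $R$. Use (2.2) and Proposition 9 to compare $\int u(t)\varphi_h$ with its limit at $T$. With $\vartheta=h/R$, estimate (5.1) becomes
$$\mathcal A(\vartheta r,I)\le Ch\varepsilon'+C_h(\varepsilon')^{1+\alpha}+C_h\varepsilon'\frac\tau{r^2}+C\Theta(\vartheta r).\tag{7.2}$$

Let $\varrho_i=\vartheta^i\varrho_0$.

- In case (A), put $\varepsilon^{(i)}=\varrho_i^\delta$ and $k=3n/\delta$.
- In cases (B) and (C), put $\delta=0$, $\varepsilon^{(i)}=\varepsilon$ and $k=1$. In case (C), $\varepsilon$ is small in terms of $K$.

Choose $h$ with $Ch\le\vartheta^\delta/4$. Then choose $c_*\le R^{-2}$ with $C_hc_*\le\vartheta^\delta/4$. Then take $\varepsilon$ and $\varrho_0$ small.

By (2.1), (7.1) and weak convergence, we can choose $\tau\le c_*\varrho_0^2$ so small that $\mathcal A(\varrho_0,I)\le\varepsilon^{(0)}$ and $\mathcal D(\varrho_0,I)\le1$. We claim that
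$$\mathcal A(\varrho_i,I)\le\varepsilon^{(i)},\qquad\mathcal D(\varrho_i,I)\le(\varepsilon^{(i)})^{-k}\qquad\text{as long as }\tau\le c_*\varrho_i^2 .\tag{7.3}$$

The bound on $\mathcal A$ propagates by (7.2), since each of its four terms is at most $\varepsilon^{(i+1)}/4$. In case (A), (7.1) gives $\mathcal D(\varrho_i,I)\le C(u)\varrho_i^{-2n}\le\varrho_i^{-3n}$, as required.

In cases (B) and (C) we propagate the stronger bound $\mathcal D(\varrho_i,I)\le1$. Rescale $\varrho_i$ to $R$. It suffices to show
$$\Phi\le C\theta\quad\text{on }B_6\times I,\tag{7.4}$$
because Lemma 8 then gives $\mathcal D(h,I)\le C_h(\theta^{1/4}+\varepsilon/\theta)\le1$.

In case (B), $u$ depends on only three variables. So $m(x,r)\le C\varepsilon/r$ for $r\le1$, and $\Phi\le C\varepsilon$.

In case (C), fix $x\in B_6$. As in Step 1 of Proposition 9, $\Phi_\theta\le\theta$ on $I$ and $\int_I\sigma(x,1,t)\,dt\le\theta$. The bound on $u_T$ gives, for $0<a\le\theta$,
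$$\lim_{t\to T}\Phi_a(x,t)\le\theta+CK\theta^2\le2\theta .$$
Take $t$ close to $T$ and $a^3=(T-t)/2$. By (4.1), on $[t,T)$ we have
$$\Phi_a\le3\theta+C(T-t)|\log a|\le4\theta .$$
Lemma 7(i), with $4\theta$ in place of $\theta$, gives $\Phi(x,t)\le16\theta$ for all $t$ close to $T$. Lemma 7(ii), with $a=\theta$, then gives (7.4). This proves (7.3).

*Conclusion.* At the last index $i$ in (7.3), $\varrho_i$ is comparable to $\sqrt\tau$, with constants depending only on $\vartheta$ and $c_*$. Hence
$$\mathcal A(\sqrt\tau,I)\le C'\varepsilon^{(i)},\qquad\mathcal D(\sqrt\tau,I)\le(C'\varepsilon^{(i)})^{-k-1}.$$
Theorem 3, with exponent $k+1$, shows that $0\notin\mathcal S$. ∎
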